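\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{remark}{Remark}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem{definition}[proposition]{Definition}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\GR}{\mathbb G_R}
\newcommand{\CD}{\mathcal D}
\newcommand{\CH}{\mathcal H}
\newcommand{\CN}{\mathcal N}
\newcommand{\eps}{\varepsilon}
\newcommand{\ii}{\mathrm i}
\newcommand{\wick}[1]{{:}#1{:}}
\renewcommand{\Re}{\operatorname{Re}}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[A massless phase for the two-component $\phi^4_2$ field]
{A massless phase for the two-component $\phi^4$ field in two dimensions}
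\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the slow decay of correlations that the Berezinskii--Kosterlitz--Thouless theory predicts for the two-component Euclidean $\phi^4_2$ field. For every coupling constant and every $\eta>0$, the two-point function is at least $c(1+|x|)^{-\eta}$ once the renormalized chemical potential is large, uniformly in the ultraviolet cutoff. The Hubbard--Stratonovich formula and the Laplace method turn the field in a network of wells into a perturbed $XY$ model. The perturbation is then cancelled exactly by averaging over magnetic fluxes.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background, motivations and open questions}

In \cite{LW}, Leplaideur and Watbled study Gibbs measures with a quadratic mean-field energy. They linearize the energy by the Hubbard--Stratonovich formula and apply the Laplace method to the auxiliary variable. In their $XY$ example at low temperature the maxima form a circle, so that a large system behaves like one plane rotator. We use this mechanism to build rotators out of a quantum field, and so to settle a question of a different kind.

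The field is the complex, or two-component, $\phi^4_2$ field. It also describes the two-dimensional Bose gas in a classical field limit \cite{FKSS}. At weak coupling its correlations decay exponentially; see \cite{GJS1,BFSo}. The one-component field has an ordered phase \cite{GJS2}, and so does the two-component field in dimension three \cite{FSS}. In dimension two a continuous symmetry cannot break \cite{Col}. One expects instead a phase with power-law decay \cite{Ber,KT}, whose threshold has been studied in the physics literature \cite{FH,PRS}. To our knowledge, it had not been proved that exponential decay fails for any value of the parameters.

\bigskip

On a fixed lattice much more is known. Fr\"ohlich and Spencer \cite{FS} proved the power-law lower bound for the $XY$ model. Other proofs of the transition \cite{EL,AHPS} rest on the delocalization theorem of Lammers \cite{Lam}, and the recent preprint \cite{OAI} addresses the critical point itself. Wells' inequality transfers such bounds to spins of fluctuating length; see \cite{DG}. These results are not uniform in the lattice spacing. In lattice units, the single-site weight of the field has the same Gaussian limit whether the field is massive or not. Moreover the limiting field is a distribution, which has no phase at a point.

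\bigskip

Theorem \ref{th-rot} is a finite-size criterion for slow decay. It allows the rotators to carry arbitrary internal variables. Its proof linearizes a nonlocal function of the currents, by writing it as an average of characters against a \emph{positive} density. The characters act on the field as magnetic fluxes, and fluxes can only lower correlations \cite{Gin,MMP}. Garban and Spencer \cite{GS} used this last inequality with independent fluxes to get long-range order in dimension $d\ge3$. Here the law of the fluxes is designed so that the averaged model is exactly a prescribed height function model. For that model we use a finite-volume form of the argument of Lammers, with a crossing symmetry in the spirit of \cite{Aiz}.

Theorem \ref{th-field} is the main result. It gives the power-law lower bound for the field, with an arbitrarily small exponent and uniformly in the cutoff.

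We do not prove a matching upper bound, and our method does not give the true exponent. Determining that exponent, and the behaviour at the transition, are natural next questions.

\subsection{Settings and results}

\subsubsection{Rotators with internal variables}
Let $R\ge2$ and $\GR=\{1,\ldots,R\}^2$. Its nearest-neighbour edges $e=(i,j)$ are oriented to the right or upwards. Each site carries a uniform angle $\theta_i$ and a random element $\omega_i$ of some measurable space. All these variables are independent.

An \emph{array of rotators} is given by positive functions $g_i(\omega_i)$ and $F_e(\vartheta)=F_e(\vartheta;\omega_i,\omega_j)$, where $\vartheta\in\R/2\pi\Z$, and by complex functions $o_i(\omega_i)$. For a family of angles $\delta=(\delta_e)$, called a \emph{twist}, set
\[
Z(\delta)=\E\Big[\prod_i g_i\prod_{e=(i,j)}F_e(\theta_i-\theta_j+\delta_e)\Big].
\]
We assume that $Z(\delta)$ is finite and write $\langle\cdot\rangle_\delta$ for the corresponding normalized expectation. Let $\widehat F_e(n)=\frac1{2\pi}\int_0^{2\pi}e^{-\ii n\vartheta}F_e(\vartheta)\,d\vartheta$.

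\begin{definition}
Let $q\ge1$ be an integer. The array is \emph{$q$-stiff} if all the random variables
\[
g_i-1,\qquad g_io_i-1,\qquad \widehat F_e(n)-1\quad(|n|\le4q)
\]
have $L^5$ norm at most $10^{-12}$.
\end{definition}

\begin{theorem}\label{th-rot}
\textbf{Slow decay for stiff arrays.}
For every $q$-stiff array there are a site $a$ in the top row of $\GR$ and a site $b$ in the bottom row such that
\[
\sup_\delta\big|\big\langle o_a\overline{o_b}\,e^{\ii q(\theta_a-\theta_b)}\big\rangle_\delta\big|\ge\frac1{4R^2}.
\]
\end{theorem}

\subsubsection{The two-component field}
Let $0<\eps\le1$. For functions on $\eps\Z^2$ we write $\int f=\eps^2\sum_xf(x)$, and we use this integral to define $\|f\|_p$ and operator kernels. The Dirichlet form is
\[
\CD(\phi)=\sum_{x\sim y}|\phi_x-\phi_y|^2=\int\bar\phi\,(-\Delta_\eps\phi),
\]
each bond being counted once. Let $C_\eps=(1-\Delta_\eps)^{-1}$. Its diagonal value $c_\eps$ is decreasing in $\eps$, and $c_\eps=\frac1{2\pi}\log\frac1\eps+O(1)$. The Wick power with variance $c$ is
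\[
\wick{|\phi|^4}_c=|\phi|^4-4c|\phi|^2+2c^2 .
\]
Let $\lambda>0$, $\mu\in\R$, and let $\Omega\subset\eps\Z^2$ be finite. We denote by $\langle\cdot\rangle_\Omega$ the expectation for the density proportional to $e^{-H}$ on complex functions vanishing outside $\Omega$, where
\[
H(\phi)=\CD(\phi)+\int_\Omega\Big(\frac\lambda2\,\wick{|\phi|^4}_{c_\eps}-\mu|\phi|^2\Big).
\]
The two-point function is $\tau_\Omega(x,y)=\langle\phi_x\bar\phi_y\rangle_\Omega$. The $\phi^4_2$ field is obtained by letting $\eps\to0$ and $\Omega$ grow, with $\lambda$ and $\mu$ fixed \cite{GRS}.

\begin{theorem}\label{th-field}
\textbf{Massless phase.}
For all $\lambda>0$ and $\eta>0$ there are positive constants $\mu_0,\eps_0,c,C$ with the following property. If $\mu\ge\mu_0$, $\eps\le\eps_0$ and $x\in\eps\Z^2$, then
\[
\tau_\Omega(0,x)\ge c\,(1+|x|)^{-\eta}
\]
for every finite $\Omega$ containing all lattice points within distance $C(1+|x|)$ of the origin.
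\end{theorem}

\begin{remark}
No constant depends on $\eps$, and the volume is finite. The bound therefore survives the continuum limit and the infinite-volume limit, taken in either order. $\blacksquare$
\end{remark}

\subsection{Plan of the paper}
Section \ref{sec-rot} contains the proof of Theorem \ref{th-rot}. We first treat one model with bounded currents. We then construct a law on the twists which turns any stiff array into that model.

Section \ref{sec-field} contains the proof of Theorem \ref{th-field}. Correlation inequalities let us confine the field to a network of wells, each with a single unstable mode. The Hubbard--Stratonovich variables of these modes form a stiff array.

Section \ref{sec-app} draws the consequences for the continuum field and for the weakly coupled lattice field.

\section{Proof of Theorem \ref{th-rot}}\label{sec-rot}

\subsection{A model with bounded currents}
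Triangulate $\GR$ by adding the oriented diagonals $(i,i+(1,1))$. A \emph{current} $k=(k_t)$ assigns an integer to each edge $t$ of the triangulation, and $\dv k$ is its outflow minus its inflow. Set
\[
\mathsf p(0)=1,\qquad\mathsf p(\pm1)=\tfrac12,\qquad\mathsf p(\pm2)=\tfrac14,\qquad \mathsf p(l)=0\ \text{ for }|l|\ge3,
\]
and $\mathsf p(k)=\prod_t\mathsf p(k_t)$. We shall need that
\begin{equation}\label{eq-pos}
\mathsf w(\vartheta):=\sum_l\mathsf p(l)e^{\ii l\vartheta}=\tfrac14+\big(\cos\vartheta+\tfrac12\big)^2\ge\tfrac14 .
\end{equation}
Let $\mathsf Z$ be the sum of $\mathsf p(k)$ over currents with $\dv k=0$. Let $\mathsf Z_{ab}$ be the sum over currents with $\dv k=\mathbf 1_b-\mathbf 1_a$. By symmetry $\mathsf Z_{ab}=\mathsf Z_{ba}$.

\begin{proposition}\label{prop-target}
There are $a$ in the top row and $b$ in the bottom row with $\mathsf Z_{ab}\ge\mathsf Z/(2R^2)$.
\end{proposition}

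\begin{proof}
A current with zero divergence is the gradient of a unique integer height function $h$ on the triangles, extended by $0$ outside the square. For an edge with heights $h,h'$ on its two sides, put $s=|h-\frac12|$ and $s'=|h'-\frac12|$. Then
\[
\mathsf p(h-h')=\mathsf p(s+s')+\big[\mathsf p(s-s')-\mathsf p(s+s')\big]\,\mathbf 1\{(h-\tfrac12)(h'-\tfrac12)>0\},
\]
and both terms are nonnegative. Expand the product over edges, and call an edge \emph{bonded} if it takes the second term. Dividing by $\mathsf Z$ gives a probability $\PP$ on heights and bonded edges. An edge is \emph{low} if it is bonded and both its heights are at most $0$.

$\bullet$ Step 1. Fix $a$ and $b$. They cut the boundary into two arcs, and we attach one outer face to each arc. Up to the order of $a$ and $b$, the currents counted by $\mathsf Z_{ab}$ are the gradients of height functions equal to $0$ on the first outer face and to $1$ on the second.

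Group the faces into clusters by joining them across bonded edges. Suppose that the two outer faces lie in different clusters, and replace $h$ by $1-h$ on the cluster of the second. This preserves the weight, and it is a bijection onto the configurations in the expansion of $\mathsf Z_{ab}$. The cluster of a face of height $0$ uses only low edges. Hence
\begin{equation}\label{eq-flip}
\mathsf Z_{ab}/\mathsf Z\ge\PP(a\text{ and }b\text{ are joined by a path with no low edge}).
\end{equation}

$\bullet$ Step 2. Define \emph{high} edges by applying the same rule to $-h$. Given $h$, only an edge with heights $(0,0)$ can be of both kinds, and it is of each kind with probability $1-\mathsf p(1)/\mathsf p(0)=\frac12$. We can thus couple the two definitions, independently over edges, so that no edge is both low and high.

Suppose that every path from the top row to the bottom row contains a low edge. By planar duality, some dual path crosses the square from left to right through low edges. If also every path from the left column to the right column contains a high edge, some dual path crosses from top to bottom through high edges. These two dual paths visit a common triangle, and each crosses two of its three sides. Some edge is then both low and high, which is impossible.

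The two suppositions have the same probability, by the symmetry $h\mapsto-h$ and the exchange of coordinates. So the first has probability at most $\frac12$. Summing \eqref{eq-flip} over the $R^2$ pairs $(a,b)$ gives the result.
\end{proof}

\subsection{A cluster expansion}
We use the following form of the Koteck\'y--Preiss theorem \cite{KP} twice.

\begin{lemma}\label{lem-KP}
Let $\mathbf E$ denote integration against a finite product, indexed by sites $i$, of complex measures of total mass $1$. Let $(f_v)$ be a finite family of functions, where $f_v$ depends only on the coordinates in a nonempty set $X_v$. Suppose that $|\mathbf E\prod_{v\in\mathcal V}f_v|\le\prod_{v\in\mathcal V}\epsilon_v$ for every subfamily $\mathcal V$. Suppose also that, for some $A\ge0$ and $s\le1$,
\[
\sum_{v:\,X_v\ni i}\epsilon_v\,e^{(A+2)|X_v|}\le s\qquad\text{for all }i .
\]
Then $\mathbf E\prod_v(1+f_v)=\exp\sum_Y\Phi_Y$, the sum being over nonempty sets of sites. The number $\Phi_Y$ depends only on the $f_v$ with $X_v\subset Y$. Moreover $|\Phi_Y|\le\Phi^*_Y$, where the $\Phi_Y^*$ depend only on the $X_v$ and $\epsilon_v$, and
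\[
\sum_{Y\ni i}\Phi^*_Y\,e^{A|Y|}\le s\qquad\text{for all }i.
\]
\end{lemma}

\begin{proof}
A polymer is a nonempty subfamily that is connected for the relation $X_v\cap X_{v'}\neq\emptyset$. Its support is the union of its sets $X_v$, and its activity is $\mathbf E\prod f_v$. Expanding the product gives the partition function of polymers with disjoint supports.

Put $y_v=\epsilon_ve^{(A+1)|X_v|}$. Consider trees of distinct indices rooted at $v$, in which adjacent indices have intersecting sets. Weight a tree by the product of the $y_{v'}$ over its non-root vertices. By induction on the depth, their total weight is at most
\[
\exp\sum_{v':\,X_{v'}\cap X_v\ne\emptyset}y_{v'}e^{|X_{v'}|}\le e^{|X_v|}.
\]
Hence the sum of $\prod y_v$ over polymers whose support contains $i$ is at most $s$.

This is the hypothesis of \cite[Theorem 5.4]{FV} for the activities $e^{A|\mathrm{supp}|}\prod\epsilon_v$, with size function $|\mathrm{supp}|$. That theorem gives absolute convergence of the cluster series. It bounds the sum over clusters containing a given polymer by its activity times $e^{|\mathrm{supp}|}$. Let $\Phi_Y$ be the sum of the terms with support $Y$ in the series for the true activities. Let $\Phi^*_Y$ be the same sum of absolute values for the activities $\prod\epsilon_v$. The stated bounds follow.
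\end{proof}

\subsection{The auxiliary density}
Let $n=(n_e)$ be any integer function on the edges of $\GR$ with $|n_e|\le4q$. Set
\[
W(n)=\E\Big[\prod_ig_i\prod_e\widehat F_e(n_e)\Big].
\]
Let $a,b$ be given by Proposition \ref{prop-target}. Define $W_{ab}(n)$ in the same way, with $g_ao_a$ and $g_b\overline{o_b}$ in place of $g_a$ and $g_b$.

The factors fall into five classes of independent variables: the sites, and four matchings of edges. By H\"older's inequality, Lemma \ref{lem-KP} applies with $\epsilon_v=10^{-12}$, $A=9$ and $s=\frac1{10}$. Thus
\begin{equation}\label{eq-W}
W(n)=\exp\sum_Y\Phi_Y(n),\qquad|\Phi_Y(n)|\le\Phi_Y^*,\qquad\sum_{Y\ni i}\Phi^*_Ye^{9|Y|}\le\tfrac1{10},
\end{equation}
and $\Phi_Y(n)$ depends only on the $n_e$ for which both ends of $e$ lie in $Y$. The same holds for $W_{ab}$, with the same terms unless $Y$ contains $a$ or $b$. So $W_{ab}(n)/W(n)=e^\zeta$ with $|\zeta|\le\frac25$, and
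\begin{equation}\label{eq-ratio}
\Re\frac{W_{ab}(n)}{W(n)}\ge\frac12 .
\end{equation}

Each edge $t$ of the triangulation is given a \emph{route} in $\GR$. An edge of $\GR$ is its own route. The route of a diagonal goes one step right and then one step up. For a current $k$ with $\mathsf p(k)\ne0$, put
\[
n_e(k)=q\sum_{t:\ e\in\mathrm{route}(t)}k_t .
\]
Each $e$ lies on at most two routes, so $|n_e(k)|\le4q$. Also $\dv n(k)=q\dv k$. We define the trigonometric polynomial
\[
\nu(\delta)=\sum_{k:\ \mathsf p(k)\neq0}\frac{\mathsf p(k)}{W(n(k))}\,e^{-\ii\,n(k)\cdot\delta}.
\]

\begin{proposition}\label{prop-nu}
For every twist $\delta$ we have $\nu(\delta)>0$.
\end{proposition}

\begin{proof}
Let $\delta(t)$ be the sum of the $\delta_e$ along the route of $t$. By \eqref{eq-pos}, the weights
\[
\mathsf p(l)\,e^{-\ii ql\delta(t)}/\mathsf w(q\delta(t)),\qquad|l|\le2,
\]
form a complex measure of mass $1$ and total variation at most $10$. Let $\mathbf E$ denote integration against the product of these measures over $t$. Then
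\[
\nu(\delta)=\prod_t\mathsf w(q\delta(t))\cdot\mathbf E\prod_Y(1+f_Y),\qquad f_Y(k)=e^{-\Phi_Y(n(k))}-1 .
\]
Attach the variable $k_t$ to the tail of $t$ if $t$ is an edge of $\GR$, and to the middle site of its route if $t$ is a diagonal. Each site carries at most three variables, and $f_Y$ depends only on the variables carried by $Y$.

Since $|f_Y|\le2\Phi^*_Y$, the first hypothesis of Lemma \ref{lem-KP} holds with $\epsilon_Y=2\Phi_Y^*10^{3|Y|}$. The second holds with $A=0$, by \eqref{eq-W} and the inequality $10^3e^2<e^9$. Hence $\nu$ never vanishes.

The functions $g_i$ and $F_e$ are real, so $W(-n)=\overline{W(n)}$ and $\nu$ is real. Its mean value is positive because $W(0)>0$. The torus of twists is connected, so $\nu>0$.
\end{proof}

\subsection{End of the proof}
Let $d\delta$ be the normalized Haar measure, and set
\[
Z_{ab}(\delta)=Z(\delta)\,\big\langle o_a\overline{o_b}\,e^{\ii q(\theta_a-\theta_b)}\big\rangle_\delta .
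\]
Integrating first over $\delta$ and then over the angles $\theta_i$ gives
\begin{align*}
\int e^{-\ii n\cdot\delta}Z(\delta)\,d\delta&=W(n)\,\mathbf 1\{\dv n=0\},\\
\int e^{-\ii n\cdot\delta}Z_{ab}(\delta)\,d\delta&=W_{ab}(n)\,\mathbf 1\{\dv n=q(\mathbf 1_b-\mathbf 1_a)\}.
\end{align*}
Therefore $\int\nu Z\,d\delta=\mathsf Z$, and \eqref{eq-ratio} gives $\Re\int\nu Z_{ab}\,d\delta\ge\frac12\mathsf Z_{ab}$. Since $\nu$ is positive,
\[
\sup_\delta\frac{|Z_{ab}(\delta)|}{Z(\delta)}\ge\frac{\mathsf Z_{ab}}{2\,\mathsf Z}\ge\frac1{4R^2}.
\]
This proves Theorem \ref{th-rot}.

\section{Proof of Theorem \ref{th-field}}\label{sec-field}

\subsection{Three correlation inequalities}
The next three lemmas are versions of classical results. We include short proofs for the precise forms we need. The first goes back to \cite{Gin,MMP}.

\begin{lemma}\label{lem-gin}
Let $H'$ be obtained from $H$ by adding $\sum_xM_x|\phi_x|^2$ with $M_x\ge0$, and by replacing some terms $|\phi_x-\phi_y|^2$ with $|e^{\ii\delta_{xy}}\phi_x-\phi_y|^2$. Let $\langle\cdot\rangle'$ be the expectation for $H'$. Then $|\langle F\rangle'|\le\langle F\rangle_\Omega$ for every polynomial $F$ in $\phi,\bar\phi$ with nonnegative coefficients. In particular $\tau_\Omega$ is nonnegative and increases with $\Omega$.
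\end{lemma}

\begin{proof}
We may take $F$ to be a monomial. Let $\phi=re^{\ii\theta}$ and $\phi'=r'e^{\ii\theta'}$ be independent, with energies $H$ and $H'$. Write
\[
-M_xr_x'^2=-\tfrac12M_x(r_x^2+r_x'^2)+\tfrac12M_x(r_x^2-r_x'^2).
\]
Take as reference a product measure in which the angles are uniform and $r_x,r'_x$ have the same law. The joint weight is then the exponential of a nonnegative combination of functions
\[
r^{J}\cos(l\cdot\theta)\pm r'^{J}\cos(l\cdot\theta'+\chi),\qquad J\in\Z_{\geq0}^\Omega,\quad l\in\Z^\Omega,\quad\chi\in\R .
\]
The function $\Re F(\phi)-\Re(e^{\ii\chi}F(\phi'))$ has this form too. It thus suffices to show that any product of such functions has nonnegative integral.

Each of them is a sum of two products of a factor $\frac12(r^J\pm r'^J)$ and a factor $\cos(l\cdot\theta)\pm\cos(l\cdot\theta'+\chi)$. Put $\theta=s-t$ and $\theta'=s+t$, with $s,t$ independent and uniform. Every angular factor becomes $2G(s)G(t)$, where $G(s)$ is the cosine or the sine of $l\cdot s+\chi/2$. So the angular integral is a square, up to a power of $2$. The radial factors are polynomials with nonnegative coefficients in the $r_x\pm r'_x$, and monomials in these variables have nonnegative integrals by symmetry.

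The monotonicity in $\Omega$ follows by letting some $M_x$ tend to infinity.
\end{proof}

The second is a Gaussian inequality, proved as in \cite{BFSp}.

\begin{lemma}\label{lem-gauss}
If $M$ and $M'$ are nonnegative linear combinations of the $\phi_x$, then
$\langle(M\overline{M'})^q\rangle_\Omega\le q!\,\langle M\overline{M'}\rangle_\Omega^q$.
\end{lemma}

\begin{proof}
Write $H=\CD(\phi)+\|\phi\|_2^2+\sum_xv(|\phi_x|^2)$, where $v$ is a convex quadratic polynomial. Let $\E_0$ be the Gaussian expectation defined by the first two terms. There are positive measures $\varrho_{xy}$ on $\R_+^\Omega$, given by the local times of random walks from $x$ to $y$, such that
\[
\E_0\Big[G(|\phi|^2)\prod_{l=1}^q\phi_{x_l}\bar\phi_{y_l}\Big]
=\sum_{\pi\in\mathfrak S_q}\int\E_0\,G\Big(|\phi|^2+\sum_ls^l\Big)\prod_l\varrho_{x_ly_{\pi(l)}}(ds^l)
\]
for bounded $G$. Indeed, for exponential $G$ this is Wick's theorem combined with the Feynman--Kac formula, and Laplace transforms determine measures.

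Take $G(s)=\exp(-\sum_xv(s_x))$ and put $\mathcal Z(s)=\E_0\,G(|\phi|^2+s)$. By the case $q=1$, the ratio $\int\mathcal Z(s+s')\varrho_{xy}(ds')/\mathcal Z(s)$ is the two-point function for the potentials $v(\cdot+s_x)$. These differ from $v$ by a constant and a nonnegative mass term. By Lemma \ref{lem-gin} the ratio is at most $\tau_\Omega(x,y)$. Integrating over $s^q,\ldots,s^1$ in turn bounds each moment by $\sum_\pi\prod_l\tau_\Omega(x_l,y_{\pi(l)})$, and the lemma follows.
\end{proof}

The third is the Messager--Miracle-Sol\'e inequality \cite{MMS}.

\begin{lemma}\label{lem-mms}
Let $x\mapsto x^*$ be a reflection of the lattice which preserves $\Omega$. If $x$ and $y$ lie in the same closed half-plane of the mirror, then $\tau_\Omega(x,y^*)\le\tau_\Omega(x,y)$.
\end{lemma}

\begin{proof}
There is equality if $x$ or $y$ is on the mirror. For each site $z$ in the open half-plane, introduce four real variables by
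\[
\sqrt2\,\phi_z=a_z+b_z+\ii(c_z-d_z),\qquad\sqrt2\,\phi_{z^*}=a_z-b_z+\ii(c_z+d_z).
\]
On the mirror write $\phi_z=a_z+\ii c_z$. Then $|\phi_z|^4+|\phi_{z^*}|^4+4a_zb_zc_zd_z$ is even in each variable, and so are $|\phi_z|^2+|\phi_{z^*}|^2$ and $\Re(\phi_z\bar\phi_{z^*})$. Hence $-H$ is the sum of a function even in each variable and a polynomial with nonnegative coefficients. Expanding the exponential of that polynomial gives $\langle b_xb_y\rangle_\Omega\ge0$. Finally $2\langle b_xb_y\rangle_\Omega=\tau_\Omega(x,y)-\tau_\Omega(x,y^*)$.
\end{proof}

\subsection{A network of wells}\label{sub-net}
Until Subsection \ref{sub-end} we assume that $\eps=1/(N+1)$, where $N$ is an integer larger than an absolute constant. Sites are named by their integer coordinates, while distances are measured in $\eps\Z^2$. In this subsection all constants are absolute.

\subsubsection{Geometry}
Let $L$ be an integer such that $\ell=\eps(L+1)$ is at least a large absolute constant $\ell_0$. The \emph{well} $S=\{1,\ldots,N\}^2$ has four \emph{channels}: the set $\{N+1,\ldots,N+L\}\times\{1,\ldots,N\}$ and its images under the rotations of $S$. The union of $S$ and its channels is the \emph{cross} $X$.

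For $i\in\GR$, let $S_i$ and $X_i$ be the translates of $S$ and $X$ by $(N+L)i$. The network is $\CN=\bigcup_iX_i$. Each edge $e=(i,j)$ of $\GR$ corresponds to the channel shared by $X_i$ and $X_j$. The other channels are \emph{dead ends}. Two distinct channels never contain adjacent sites. A \emph{cell} is a well or a channel.

The channels have width $1$. So the discrete Poincar\'e, Sobolev and trace inequalities give, for $f$ supported in $X$,
\begin{equation}\label{eq-sob}
\|f\|_p^2\le C_p\,\CD(f)\quad(2\le p<\infty),\qquad\eps\sum_{y=1}^N|f(N,y)|^2\le C\,\CD(f).
\end{equation}

Let $\CH$ be the space of functions supported in $X$ which are discrete harmonic at every site of the four channels, and let $\CH_i$ be its translates. A function $\phi$ on $\CN$ decomposes uniquely as $\sum_i\phi_i+\sum_ew_e$, with $\phi_i\in\CH_i$ and $w_e$ supported in the channel $e$. Here $e$ runs over all channels. By harmonicity,
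\begin{equation}\label{eq-dec}
\CD(\phi)=\sum_i\CD(\phi_i)+\sum_e\CD(w_e)-2\sum_{(i,j)}\Re P(\phi_i,\phi_j),
\end{equation}
where the last sum is over the edges of $\GR$ and $-P$ is the sesquilinear form of $\CD$.

\subsubsection{Transmission through a channel}
For $1\le k\le N$ let $s_k(y)=\sqrt2\sin(\pi\eps ky)$, and define $\kappa_k>0$ by $\sinh(\kappa_k/2)=\sin(\pi\eps k/2)$. Then $\kappa_k$ increases with $k$, and $c\eps k\le\kappa_k\le\pi\eps k$. For $f\in\CH$ put $\xi_k(f)=\eps\sum_{y=1}^Ns_k(y)f(N,y)$. By \eqref{eq-sob}, $|\xi_k(f)|^2\le C\CD(f)$. Separation of variables gives
\begin{equation}\label{eq-modes}
f(N+l,y)=\sum_k\xi_k(f)\,s_k(y)\,\frac{\sinh(\kappa_k(L+1-l))}{\sinh(\kappa_k(L+1))},\qquad0\le l\le L+1 .
\end{equation}
In particular, if $x$ is at distance $d\ge1$ from $S$, then
\begin{equation}\label{eq-decay}
|f(x)|\le Ce^{-cd}\,\CD(f)^{1/2}.
\end{equation}
For neighbouring wells, take the coefficients $\xi_k$ on the two sides which face each other. Summation by parts and \eqref{eq-modes} give
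\begin{equation}\label{eq-P}
P(\phi_i,\phi_j)=\sum_kp_k\,\overline{\xi_k(\phi_i)}\,\xi_k(\phi_j),\qquad p_k=\frac{\sinh\kappa_k}{\eps\sinh(\kappa_k(L+1))}.
\end{equation}
We have $p_k\asymp ke^{-\kappa_k(L+1)}$. As $L+1\ge1/\eps$, it follows that
\begin{equation}\label{eq-pk}
\sum_kp_k\asymp p_1\asymp e^{-\kappa_1(L+1)}.
\end{equation}

\subsubsection{The spectral gap of a well}
Let $m_1\le m_2\le\cdots$ be the eigenvalues of $\CD$ on $\CH$ with respect to the scalar product $(f,f')_S=\int_S\bar ff'$. Let $u$ be a first eigenfunction with $(u,u)_S=1$, and let $u_i\in\CH_i$ be its translates.

\begin{lemma}\label{lem-gap}
We have $m_1\le9$ and $m_2\ge9.5$, and $u$ can be chosen nonnegative and invariant under the symmetries of $X$. Moreover $\int_Bu^4\asymp1$ for each of the five cells $B$ of $X$. For neighbours $i,j$,
\[
T:=P(u_i,u_j)\asymp e^{-\kappa_1(L+1)} .
\]
\end{lemma}

\begin{proof}
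Dropping the bonds not contained in $S$ shows that $m_2$ is at least the second Neumann eigenvalue $4\eps^{-2}\sin^2(\pi/2N)$ of $S$. This tends to $\pi^2>9.5$.

On the infinite continuous cross, consider the function equal to $\sin\pi x_1+\sin\pi x_2$ on $[0,1]^2$ and to $e^{-\pi d}\sin\pi y$ on each arm. Here $d$ is the distance to the square and $y$ the transverse coordinate. Its Rayleigh quotient is
\[
\frac{\pi^2+2\pi}{1+8/\pi^2}<8.93 .
\]
Cut it off far along the arms, restrict it to the lattice, and make it harmonic in the channels. The last operation lowers the energy. We get $m_1\le9$ if $N$ and $\ell_0$ are large. The first eigenvalue is thus simple. Since $\CD(|u|)\le\CD(u)$, the claims on the sign and symmetry of $u$ follow.

Let $\chi=\sin(\pi\eps x_1)\sin(\pi\eps x_2)$. This is the Dirichlet ground state of $S$, with eigenvalue $m_D\ge19$. We have $-\Delta_\eps u=m_1u$ on $S$. Green's formula and \eqref{eq-modes} give
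\[
(m_D-m_1)(\chi,u)_S=4\sin(\pi\eps)\sum_{y=1}^N\sin(\pi\eps y)\,u(N+1,y)\le C\xi_1(u).
\]
By \eqref{eq-sob}, $\|u\|_4\le C$. So half of $\int_Su^2$ comes from a square $S'\subset S$ on which $\chi\ge c$. Then $\int_{S'}u\ge c$ by H\"older's inequality. Hence $(\chi,u)_S\ge c$ and $\xi_1(u)\ge c$.

The lower bound on $\int_Bu^4$ follows from \eqref{eq-modes} for a channel, and from $(u,u)_S=1$ for the well. By symmetry $T=\sum_kp_k\xi_k(u)^2$, and \eqref{eq-pk} concludes the proof.
\end{proof}

\subsection{The Hubbard--Stratonovich variables}

\subsubsection{Choice of the parameters}
Fix $K\ge1$ and $\Lambda_0\ge1$, and let $\lambda$ be small. Set
\[
\alpha^2=\frac K{2T},\qquad\Lambda=\frac{\lambda\alpha^4}2\int_Xu^4,\qquad\Lambda_B=\frac{\lambda\alpha^4}2\int_Bu^4 .
\]
The number $\Lambda_B$ depends only on whether the cell $B$ is a well or a channel, and we use it for all cells of $\CN$. By Lemma \ref{lem-gap}, $\Lambda\asymp\lambda K^2e^{2\kappa_1(L+1)}$. We choose the least $L$ with $\ell\ge\ell_0$ and $\Lambda\ge\Lambda_0$. Then $\Lambda\le C\Lambda_0$.

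From now on, constants may depend on $K$ and $\Lambda_0$, and $o(1)$ refers to $\lambda\to0$. All estimates are uniform in $\eps$ and $R$. We have
\[
\alpha\asymp\lambda^{-1/4},\qquad T\asymp\lambda^{1/2},\qquad\ell\asymp\log(1/\lambda),\qquad\Lambda_B\asymp1 .
\]
Define $\gamma>0$ by $\alpha^2\gamma/(1+\gamma)=2\Lambda$, and put $m=m_1+\gamma$. For small $\lambda$ we have $m\le9.2$.

\subsubsection{Linearization}
The form $\CD(f)-m(f,f)_S$ on $\CH$ has exactly one negative eigenvalue, with eigenfunction $u$. We write it as a positive form minus a mean-field term:
\[
\CD(f)-m(f,f)_S=Q(f)-(1+\gamma)\,|(u,f)_S|^2 .
\]
Then $Q(u)=1$, and $Q\ge c\,\CD$ by Lemma \ref{lem-gap}. For $y\in\C$ we have $Q(f-yu)=Q(f)-2\Re(\bar y\,(u,f)_S)+|y|^2$. The Hubbard--Stratonovich formula for the mean-field term therefore reads
\begin{equation}\label{eq-HS}
e^{-\CD(f)+m(f,f)_S}=\mathrm{const}\int_\C e^{-Q(f-\alpha zu)}\,e^{2\Lambda|z|^2}\,d^2z .
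\end{equation}

Let $w_i$ be the Gaussian field on $\CH_i$ with density proportional to $e^{-Q}$. Let $w_e$ be the Gaussian field on the channel $e$ with density proportional to $e^{-\CD}$. We take all these fields independent and set
\[
c(x)=\sum_i\E|w_i(x)|^2+\sum_e\E|w_e(x)|^2 .
\]

\begin{lemma}\label{lem-var}
For all $x\in\CN$ we have $c(x)\le c_\eps+C$.
\end{lemma}

\begin{proof}
Choose $i$ such that $x\in X_i$ and $x$ is at distance at least $1$ from the other wells. At most one field $w_j$ with $j\ne i$ is nonzero at $x$, and its variance there is bounded by \eqref{eq-decay}.

The sum of $w_i$ and the four adjacent fields $w_e$ has density proportional to $e^{-Q}$ on the space of all functions on $X_i$, where $Q$ is given by the same formula. The operator of this form is $G^{-1}-E$. Here $G$ is the inverse of $1-\Delta_\eps$ with Dirichlet conditions outside $X_i$, and $\|E\|\le C$. Also $G^{-1}-E\ge c$ by \eqref{eq-sob}. The identity
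\[
(G^{-1}-E)^{-1}=G+G\big(E+E(G^{-1}-E)^{-1}E\big)G
\]
bounds the variance at $x$ by $G(x,x)+C\|G(x,\cdot)\|_2^2$. Finally $0\le G\le C_\eps$ entrywise, and $\|C_\eps(x,\cdot)\|_2\le C$.
\end{proof}

For a cell $B$ put $V_B(\phi)=\frac\lambda2\int_B\wick{|\phi|^4}_{c(x)}$. The \emph{comparison energy} on $\CN$ is
\[
H'(\phi)=\CD(\phi)-m\sum_i\int_{S_i}|\phi|^2+\sum_BV_B(\phi).
\]
Given a twist $\delta$, we define $H'_\delta$ as follows. For each edge $e=(i,j)$ of $\GR$, and each bond from a site $x\in S_i$ to a site $y$ of the channel $e$, replace $|\phi_x-\phi_y|^2$ by $|e^{\ii\delta_e}\phi_x-\phi_y|^2$.

Take $\Omega=\CN$ in the definition of $H$. Up to a constant, $H'-H$ is a mass term with coefficient at least $\mu-m+2\lambda(c_\eps-c(x))$. By Lemma \ref{lem-var},
\begin{equation}\label{eq-dom}
\text{Lemma \ref{lem-gin} applies to $H$ and $H'_\delta$ when $\mu\ge10$ and $\lambda$ is small.}
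\end{equation}

\subsubsection{The array of rotators}
We split the weight $e^{2\Lambda|z|^2}$ in \eqref{eq-HS} by means of
\[
U(r)=(r-1)^2\min(r+1,3)^2,\qquad\Theta(r)=U(r)+2r^2-1\qquad(r\ge0).
\]
Note that $\Theta(r)\le r^4$, with equality for $r\le2$, and that $|\Theta(r)|\le C(1+r^2)$. Up to a constant factor, $e^{2\Lambda r^2}$ is the product of $e^{-\Lambda U(r)}$ and of the five terms $e^{\Lambda_B\Theta(r)}$, $B\subset X$.

Let the $r_i$ be independent of each other and of the Gaussian fields, with law proportional to $re^{-\Lambda U(r)}dr$. Put $\omega_i=(r_i,w_i)$ and $\psi_i=\alpha r_iu_i+w_i$. Write $\E_e$ for the expectation over $w_e$, and $I_n$ for the modified Bessel functions. We define
\begin{align*}
g_i&=e^{\Lambda_{S}\Theta(r_i)-V_{S_i}(\psi_i)}\prod_{e\text{ dead end of }X_i}\E_e\,e^{\Lambda_e\Theta(r_i)-V_e(\psi_i+w_e)},\\
F_e(\vartheta)&=\frac{e^{2\Re P(e^{\ii\vartheta}\psi_i,\psi_j)}}{I_0(K)}\;\E_e\,e^{\Lambda_e\Theta(r_i)+\Lambda_e\Theta(r_j)-V_e(e^{\ii\vartheta}\psi_i+\psi_j+w_e)},\\
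o_i&=\big(r_i+\alpha^{-1}(u_i,w_i)_{S_i}\big)^q .
\end{align*}

\begin{lemma}\label{lem-array}
Let $M_i=\int_{S_i}u_i\phi$. For every twist $\delta$, the expectation of $(M_a\overline{M_b})^q$ for the energy $H'_\delta$ equals
$\alpha^{2q}\langle o_a\overline{o_b}\,e^{\ii q(\theta_a-\theta_b)}\rangle_\delta$.
\end{lemma}

\begin{proof}
First let $\delta=0$. Insert \eqref{eq-dec} in $e^{-H'}$ and apply \eqref{eq-HS} in each cross, with $z=r_ie^{\ii\theta_i}$. The law of $w_i$ is rotation invariant, so we may write $\phi_i=e^{\ii\theta_i}\psi_i$. Integration over the $w_e$ then gives the weight $\prod_ig_i\prod_eF_e(\theta_i-\theta_j)$, up to a constant. On $S_i$ we have $\phi=\phi_i$, hence $M_i^q=\alpha^qe^{\ii q\theta_i}o_i$.

A twist changes only the integral over the sites of each channel $e=(i,j)$. It does so by multiplying the boundary values on $S_i$ by $e^{\ii\delta_e}$. This replaces $F_e(\theta_i-\theta_j)$ by $F_e(\theta_i-\theta_j+\delta_e)$.
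\end{proof}

\subsection{The Laplace method}

\subsubsection{The interaction in one cell}
Let $\Phi$ be the complex Gaussian field with covariance $C_\eps$. We use three standard facts, all uniform in $\eps$; see \cite{Nel,GRS}.
\begin{enumerate}
\item A Wick monomial in $\Phi,\bar\Phi$ of degree between $1$ and $4$, integrated against a function $h$, has $L^2$ norm at most $C\|h\|_2$. This holds because the powers of $C_\eps(x,\cdot)$ have bounded integrals.
\item A polynomial $Y$ of degree $k\le4$ in Gaussian variables satisfies the hypercontractive bound $\PP(|Y|>y\|Y\|_{L^2})\le Ce^{-cy^{2/k}}$.
\item Nelson's bound: for each $s\geq0$, $\E\exp(-s\int_B\wick{|\Phi|^4}_{c_\eps})$ is bounded uniformly over subsets $B$ of a unit square.
\end{enumerate}
The proof of the last fact does not depend on the number of components. With a momentum cutoff $\varkappa\geq2$ the integral is at least $-C\log^2\varkappa$. Removing the cutoff changes it by $O(\varkappa^{-c})$ in $L^2$, and one concludes by the second fact.

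Let $B$ be a cell. Below, $i$ ranges over the one or two indices with $B\subset X_i$. For complex numbers $z_i$ put $f=\alpha\sum_iz_iu_i$ and $|z|=\max_i|z_i|$. Let $w$ be the sum of the Gaussian fields which do not vanish on $B$.

\begin{lemma}\label{lem-cell}
As $\lambda\to0$,
\begin{equation}\label{eq-cellA}
\Big\|V_B(f+w)-\Lambda_B\sum_i|z_i|^4\Big\|_{L^2}=o(1)\,(1+|z|^4).
\end{equation}
For all $p,A\geq1$ there is $C$ such that, for $\lambda$ small enough and all $z$,
\begin{equation}\label{eq-cellB}
\E\,e^{-pV_B(f+w)}\le Ce^{-A|z|^2}.
\end{equation}
\end{lemma}

\begin{proof}
The field $w$ is a sum of at most three independent fields. By \eqref{eq-sob}, the quadratic form of each is at least $c(\CD+\|\cdot\|_2^2)$. So the covariance of $w$ is at most $C_1C_\eps$ as an operator, for some constant $C_1$. We can thus realize $C_1^{1/2}\Phi$ on $B$ as the sum of $w$ and an independent Gaussian field. The Wick monomials of $w$ are then conditional expectations of those of $C_1^{1/2}\Phi$. By Jensen's inequality, facts (1) and (3) hold for $w$. Cutting $B$ into $O(\ell)$ pieces and using convexity, we get
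\begin{equation}\label{eq-nelson}
\E\exp\Big(-s\int_B\wick{|w|^4}_{c(x)}\Big)\le C\qquad\text{for }0\le s\le1/\ell .
\end{equation}

Since $c(x)$ is the variance of $w(x)$, the binomial formula for Wick powers gives
\[
V_B(f+w)=\frac\lambda2\int_B|f|^4+Y_1+Y_2+Y_3+Y_4,
\]
where $Y_k$ collects the Wick monomials of degree $k$ in $w$. Put $\sigma=(\lambda\ell^{1/2})^{1/4}$, which tends to $0$. By fact (1) and \eqref{eq-sob},
\[
\|Y_k\|_{L^2}\le C\lambda\,\big\||f|^{4-k}\mathbf 1_B\big\|_2\le C\sigma^k|z|^{4-k}.
\]
On each half of a shared channel, one of the two functions $u_i$ is $O(e^{-c\ell})$ by \eqref{eq-decay}. Hence $\frac\lambda2\int_B|f|^4=(1+o(1))\Lambda_B\sum_i|z_i|^4$, and \eqref{eq-cellA} follows. By fact (2) we also have, for some $c_1>0$,
\begin{equation}\label{eq-tail}
\PP\big(V_B(f+w)<c_1|z|^4\big)\le Ce^{-c|z|^2/\sigma^2}.
\end{equation}

Adding $f$ to $w$ amounts to translating each $w_i$ by $\alpha z_iu_i$, and $Q(\alpha z_iu)=\alpha^2|z_i|^2$. The Cameron--Martin formula and H\"older's inequality give, for $s>1$,
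\[
\E\,e^{-2pV_B(f+w)}\le\big\|e^{-2pV_B(w)}\big\|_{L^s}\exp\Big(\frac{2\alpha^2|z|^2}{s-1}\Big).
\]
Take $s=\lambda^{-3/4}$. Then $\alpha^2/(s-1)\to0$ and $ps\lambda\ell\to0$. By \eqref{eq-nelson}, the right-hand side is at most $Ce^{|z|^2}$ for small $\lambda$. With \eqref{eq-tail} and the Cauchy--Schwarz inequality we obtain
\[
\E\,e^{-pV_B(f+w)}\le e^{-pc_1|z|^4}+Ce^{|z|^2/2-c|z|^2/(2\sigma^2)} .
\]
This implies \eqref{eq-cellB}.
\end{proof}

\subsubsection{Stiffness}

\begin{proposition}\label{prop-stiff}
For every $q$ one can choose $K$, $\Lambda_0$ and $\lambda_0>0$, independent of $\eps$ and $R$, such that the array is $q$-stiff for all $\lambda\le\lambda_0$.
\end{proposition}

\begin{proof}
We take three limits in turn.

$\bullet$ Step 1: $\lambda\to0$, with $K$ and $\Lambda_0$ fixed. Let $\Xi$ be the average over $k$ of $|\xi_k(w_i)|^2+|\xi_k(w_j)|^2$, with weights proportional to $p_k$. The $\xi_k(w_i)$ are Gaussian with bounded variances, so $\E e^{c\Xi}\le C$ by convexity. From \eqref{eq-P} and \eqref{eq-pk},
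\[
\big|2\Re P(e^{\ii\vartheta}\psi_i,\psi_j)-Kr_ir_j\cos\vartheta\big|\le C\alpha T\,(r_i^2+r_j^2+\Xi),
\]
and $\alpha T\to0$.

Consider the expressions defining $g_i$ and $F_e(\vartheta)$ before the expectations $\E_e$ are taken. The law of $e^{\ii\vartheta}w_i$ is that of $w_i$, so Lemma \ref{lem-cell} applies to them. By the last display, the quadratic growth of $\Theta$ and \eqref{eq-cellB}, they are bounded in every $L^p$. Their limits in probability are given by \eqref{eq-cellA}. Conditional expectation contracts $L^p$. So the differences $g_i-g_i^0$, $F_e(\vartheta)-F^0_e(\vartheta)$ and $o_i-r_i^q$ tend to $0$ in every $L^p$, uniformly in $\vartheta$, where
\begin{align*}
g_i^0&=\exp\big(-\Lambda_i'\,(r_i^4-\Theta(r_i))\big),\\
F_e^0(\vartheta)&=I_0(K)^{-1}\exp\big(Kr_ir_j\cos\vartheta-\Lambda_e(r_i^4-\Theta(r_i))-\Lambda_e(r_j^4-\Theta(r_j))\big).
\end{align*}
Here $\Lambda_i'$ is the sum of the $\Lambda_B$ over the well and the dead ends of $X_i$.

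$\bullet$ Step 2: $\Lambda_0\to\infty$, with $K$ fixed. We have $(r-1)^2\le U(r)\le9(r-1)^2$. By the Laplace method $r_i\to1$ in probability, and $\E e^{Ar_i^2}$ stays bounded for every $A$. The factors involving $r^4-\Theta(r)$ lie in $[0,1]$ and equal $1$ for $r\le2$. Therefore, in every $L^p$,
\[
g_i^0\to1,\qquad g_i^0r_i^q\to1,\qquad\widehat{F^0_e}(n)\to I_n(K)/I_0(K).
\]

$\bullet$ Step 3: $K\to\infty$. For each $n$, the ratio $I_n(K)/I_0(K)$ tends to $1$.

It remains to choose $K$ large in terms of $q$, then $\Lambda_0$ large, then $\lambda_0$ small.
\end{proof}

\subsection{End of the proof}\label{sub-end}
Fix an integer $q\ge2/\eta$, and take $K$, $\Lambda_0$ and $\lambda_0$ from Proposition \ref{prop-stiff}. Decrease $\lambda_0$ so that \eqref{eq-dom} holds and $\alpha\ge1$.

\subsubsection{The case of small coupling}
Suppose that $\lambda\le\lambda_0$, $\mu\ge10$, and $1/\eps$ is a large integer. Given $x\in\eps\Z^2$, let $R=\lceil|x_1|+|x_2|\rceil+2$. Theorem \ref{th-rot}, Lemma \ref{lem-array}, \eqref{eq-dom} and Lemma \ref{lem-gauss} provide $a$ and $b$ in opposite rows of $\GR$ such that
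\[
\frac{\alpha^{2q}}{4R^2}\le\big\langle(M_a\overline{M_b})^q\big\rangle_\CN\le q!\,\big\langle M_a\overline{M_b}\big\rangle_\CN^q .
\]
Since $u\ge0$ and $\int_Su\le1$, there are $x'\in S_a$ and $y'\in S_b$ with
\[
\tau_\CN(x',y')\ge(4\,q!\,R^2)^{-1/q}\ge c\,(1+|x|)^{-\eta}.
\]
The vector $y=y'-x'$ satisfies $\max(|y_1|,|y_2|)\ge R-1\ge|x_1|+|x_2|$. Translate $x'$ to the origin and enlarge the domain to a disc of radius $CR\ell$. By the symmetries of the disc we may assume that $y_1\ge y_2\ge0$ and $x_1,x_2\ge0$. Each of the moves
\[
(y_1,y_2)\longrightarrow(y_1,0)\longrightarrow(x_1+x_2,0)\longrightarrow(x_1,x_2)
\]
is a lattice reflection for which the origin and the new point lie in the same closed half-plane. Before each move, add to the domain its mirror image. By Lemmas \ref{lem-gin} and \ref{lem-mms}, the two-point function does not decrease in this process. The final domain lies in a disc of radius $C'R\ell$. This proves the bound in the present case.

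\subsubsection{The general case}
Let $\lambda>0$ be arbitrary and put $\rho_0=\max(1,\sqrt{\lambda/\lambda_0})$. For small $\eps$ there is $\rho\in[\rho_0,2\rho_0]$ such that $1/(\rho\eps)$ is a large integer. The dilation $x\mapsto\rho x$ identifies our measure with the one with parameters
\[
\eps'=\rho\eps,\qquad\lambda'=\frac\lambda{\rho^2},\qquad\mu'=\frac{\mu+2\lambda(c_\eps-c_{\eps'})}{\rho^2}\ge\frac\mu{\rho^2}.
\]
If $\mu\ge\mu_0:=40\rho_0^2$, then $\mu'\ge10$. Moreover $\lambda'$ stays in a compact subset of $(0,\lambda_0]$, so $\ell$ is bounded. The previous case applies, and Theorem \ref{th-field} is proved.

\section{Application to the continuum and to weak coupling}\label{sec-app}

\subsection{The continuum field}
View $\tau_\Omega$ as a positive measure on $\R^2\times\R^2$, with mass $\eps^4\tau_\Omega(x,y)$ at $(x,y)$. By a \emph{continuum two-point function} we mean any distributional limit point of these measures as $\eps\to0$ and $\Omega$ exhausts the plane, jointly or in either order, at fixed $\lambda$ and $\mu$. This includes the two-point Schwinger function of the half-Dirichlet construction \cite{GRS}.

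\begin{corollary}
Let $\lambda,\eta>0$ and $\mu\ge\mu_0(\lambda,\eta)$. Every continuum two-point function $\mathcal S$ satisfies
\[
\mathcal S(dx,dy)\ge c\,(1+|x-y|)^{-\eta}\,dx\,dy .
\]
In particular, for large $\mu$ the two-component $\phi^4_2$ field has infinite susceptibility, and its correlations do not decay exponentially.
\end{corollary}

\begin{proof}
By translation, Theorem \ref{th-field} bounds $\tau_\Omega(x,y)$ from below for all $x,y$ in a given compact set, once $\Omega$ is large and $\eps\le\eps_0$. Integrate against a nonnegative test function and pass to the limit. For the last statement take $\eta\le2$.
\end{proof}

\subsection{The weakly coupled lattice field}
Consider on $\Z^2$ the energy
\[
\sum_{x\sim y}|\phi_x-\phi_y|^2+\sum_x\Big(\frac g2|\phi_x|^4-\upsilon|\phi_x|^2\Big),
\]
and let $\tau(x)$ be the increasing limit of $\langle\phi_0\bar\phi_x\rangle$ in growing domains with zero boundary values.

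\begin{corollary}
For every $\eta>0$ there are $g_0,c,C>0$ such that, if $g\le g_0$ and
\[
\upsilon\ge\frac g{2\pi}\log\frac1g+Cg ,
\]
then $\tau(x)\ge c\,(1+\sqrt g\,|x|)^{-\eta}$ for all $x\in\Z^2$.
\end{corollary}

\begin{proof}
Apply Theorem \ref{th-field} with $\lambda=1$ and $\eps=\sqrt g$. Then $\upsilon=g(\mu+2c_\eps)$ and $2c_\eps=\frac1{2\pi}\log\frac1g+O(1)$.
\end{proof}

In the present normalization, $\frac g{2\pi}\log\frac1g+O(g)$ is the location of the transition predicted in \cite{PRS}. The corollary shows that slow decay has set in by that point, with the predicted coefficient of the logarithm.

\end{document}
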